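\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\numberwithin{equation}{section}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\tM}{\widetilde M}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title{Dynamical coherence in dimension three has only two obstructions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a chain transitive partially hyperbolic diffeomorphism of a closed 3-manifold whose fundamental group is not virtually solvable is dynamically coherent if and only if its center leaves grow subexponentially and do not merge at periodic points. We also describe the first condition in topological terms.
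\end{abstract}

\maketitle

\section{Introduction}

A continuous line field always has integral curves, but these curves need not fit together into a foliation. This article studies that problem for the center bundle of a partially hyperbolic diffeomorphism.

A diffeomorphism $f$ of a closed 3-manifold $M$ is \emph{partially hyperbolic} if $Df$ preserves a splitting $TM=E^s\oplus E^c\oplus E^u$ into line bundles, where $E^s$ is uniformly contracted, $E^u$ is uniformly expanded, and at each point the rate on $E^c$ lies strictly between the other two. The bundles $E^s$ and $E^u$ are tangent to unique foliations $W^s$ and $W^u$. One calls $f$ \emph{dynamically coherent} if there are invariant foliations tangent to $E^{cs}=E^s\oplus E^c$ and to $E^{cu}=E^c\oplus E^u$.

F. Rodriguez Hertz, J. Rodriguez Hertz and R. Ures found the first incoherent examples in dimension three \cite{HHU1}. In \cite{HHU2} they asked for necessary or sufficient conditions for coherence, and conjectured that incoherence always comes with a torus tangent to $E^{cs}$ or $E^{cu}$. Hammerlindl and Potrie proved this when $\pi_1(M)$ is virtually solvable \cite{HP}. In those manifolds chain transitive diffeomorphisms are therefore coherent. \emph{From now on, $\pi_1(M)$ is not virtually solvable.}

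In this setting the conjecture is false \cite{BGHP}. Barthelm\'e, Fenley, Frankel and Potrie showed that $f$ is incoherent if $M$ is Seifert and the action on the base has a pseudo-Anosov component \cite{BFFP1}. They also showed that if $M$ is hyperbolic and $f$ is coherent, then an iterate of $f$ is a discretized Anosov flow \cite{BFFP2}. On the other hand, there are coherent examples in the classes of some Dehn twists, built from non-transitive Anosov flows \cite{BPP,BZ}. The Dehn twist examples of \cite{BGP}, built from geodesic flows, are left undecided in \cite{BFFP1}, and the general problem is raised again in \cite[\S2]{BFP}.

The language for an answer comes from the classification of Fenley and Potrie \cite{FP}. Every chain transitive $f$ has a \emph{model} $(\phi,\beta,h)$. Here $\phi$ is a transitive Anosov flow, $\beta$ is a \emph{self orbit equivalence} of $\phi$ (a homeomorphism preserving its oriented orbit foliation), and $h$ is a continuous map homotopic to the identity with $f\circ h=h\circ\beta$. The map $h$ sends orbits to curves tangent to $E^c$, called \emph{center leaves}. Two center leaves may run together along a ray, and the origin of such a ray is a \emph{merging point}. In particular $E^c$ is not uniquely integrable at a merging point. Precise definitions are in Section \ref{s.merging}.

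Pass to a finite cover in which $M$ and the weak foliations of $\phi$ are orientable, and every piece of the JSJ decomposition is hyperbolic or is a circle bundle over an orientable surface of negative Euler characteristic (see \cite{AFW}). We allow $M$ itself to be the only piece. We say that $\beta$ is \emph{wild} if one of the following holds:
\begin{enumerate}
\item[(W1)] an iterate of $\beta$ induces, on the base of some Seifert piece, a mapping class with a pseudo-Anosov component;
\item[(W2)] some lift to $\tM$ of a positive iterate of $\beta$ commutes with the fundamental group of a hyperbolic piece, and has no periodic point in the orbit space of the lifted flow.
\end{enumerate}
Otherwise $\beta$ is \emph{tame}. Our main result is the following.

\begin{theorem}\label{t.main}
Let $f$ be a chain transitive partially hyperbolic diffeomorphism of $M$, with model $(\phi,\beta,h)$. Then $f$ is dynamically coherent if and only if
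\begin{enumerate}
\item $\beta$ is tame, and
\item no periodic point of $f$ is a merging point.
\end{enumerate}
Given {\rm(1)}, it is enough to check {\rm(2)} at the fixed points of $f^N$, for an integer $N$ that depends only on $\phi$ and $\beta$.
\end{theorem}

Together with \cite{HP}, this characterizes coherence for chain transitive diffeomorphisms of all closed 3-manifolds, and in particular for the volume preserving ones. If $M$ has no hyperbolic piece, condition (1) depends only on the homotopy class of $f$.

Tameness has a dynamical meaning, which also shows that it does not depend on the cover chosen above.

\begin{theorem}\label{t.growth}
A self orbit equivalence $\beta$ of a transitive Anosov flow on $M$ is tame if and only if the maximal length of the image under $\beta^n$ of a unit orbit segment grows subexponentially in $n$.
\end{theorem}

Condition (1) is the only obstruction carried by the pair $(\phi,\beta)$. To state this, let $\psi$ be a diffeomorphism such that $D\psi$ sends the strong unstable bundle of $\phi$ transverse to the weak stable one, and $D\psi^{-1}$ sends the strong stable bundle transverse to the weak unstable one. For large $T$, the map $f_T=\phi_T\circ\psi\circ\phi_T$ is partially hyperbolic \cite{BGHP} and has a model $(\phi,\beta_T,h_T)$ \cite{BFP}.

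\begin{theorem}\label{t.real}
For all sufficiently large $T$, if $\beta_T$ is tame then $f_T$ is dynamically coherent. Moreover, if $M$ and the weak foliations of $\phi$ are oriented, then every tame self orbit equivalence preserving these orientations is, up to displacement along the orbits, part of a model of a dynamically coherent diffeomorphism.
\end{theorem}

For instance, on the unit tangent bundle of a hyperbolic surface, the maps $f_T$ in the classes of Dehn multitwists of the surface are coherent for large $T$. We have not been able to decide the following.

\begin{question}
Is there a partially hyperbolic diffeomorphism with a tame model and a periodic merging point?
\end{question}

In Section \ref{s.growth} we show that exponential growth of center leaves forces merging. This is a quantitative form of the mechanism behind \cite{BGHP,BFFP1,BFFP2}, and it uses no topology of $M$. In Section \ref{s.wild} we show that wild maps have exponential growth, using an estimate modeled on \cite{BF}. The converse occupies Sections \ref{s.tame} and \ref{s.proof}. We measure the complexity of an orbit by the number of times it crosses a family of Birkhoff tori in the sense of Barbot \cite{Ba}. We then show that any merging can be moved to an orbit of smaller complexity, until it is found at a periodic point. Chain transitivity is used only to quote Theorem \ref{t.FP}.

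\section{Merging of center leaves}\label{s.merging}

Let $G=\pi_1(M)$, and let $\phi$ be a smooth transitive Anosov flow with an adapted metric. Unless otherwise stated we work in $\tM$. By a \emph{stable} or \emph{unstable leaf} we mean a weak leaf of the lifted flow, and we write $L(c)$ and $U(c)$ for the two leaves through an orbit $c$. The strong leaves of the flow are called \emph{horocycles}, to distinguish them from those of $f$. A horocycle meets each orbit of its weak leaf once. The $G$-translates of any leaf are dense, by transitivity. Lengths of orbit segments are measured in flow time.

The triple $(\phi,\beta,h)$ is a \emph{model} of $f$ if $f\circ h=h\circ\beta$ and the lift of $h$ given by a homotopy to the identity, which we still denote $h$, has these properties:
\begin{enumerate}
\item[(a)] it maps each orbit homeomorphically onto a properly embedded $C^1$ curve tangent to $E^c$, and the flow orients these curves coherently;
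\item[(b)] it maps each stable (unstable) leaf onto a properly embedded $C^1$ plane tangent to $E^{cs}$ (to $E^{cu}$);
\item[(c)] for an orbit $c$ in a leaf $L$, it maps the two components of $L\setminus c$ into the closures of the two components of $h(L)\setminus h(c)$.
\end{enumerate}
This is the notion of strong collapsed Anosov flow of \cite{BFP}, with the flow made smooth by Shannon's theorem \cite{Sh}. The planes in (b) form two invariant branching foliations in the sense of \cite{BI}.

\begin{theorem}[\cite{FP}, Theorem A and the final section]\label{t.FP}
A chain transitive partially hyperbolic diffeomorphism of $M$ has a model. After passing to a finite cover and an iterate that orient the bundles, the planes in {\rm(b)} form the only pair of invariant branching foliations tangent to $E^{cs}$ and $E^{cu}$.
\end{theorem}

Fix $f$ with a model. The map $h$ is onto, commutes with $G$, and is at bounded distance from the identity. To each lift $b$ of an iterate of $\beta$ corresponds a lift $\hat b$ of the same iterate of $f$, with $\hat b\circ h=h\circ b$. Every statement below about stable leaves has an unstable counterpart, obtained by reversing time.

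A flow crosses a transverse separating hypersurface at most once. This gives the following standard facts, for an orbit $c$ in a stable leaf $L$.
\begin{enumerate}
\item[(P1)] The plane $h(L)$ is saturated by $W^s$ and meets each leaf of $W^u$ at most once. Each leaf of $W^s$ meets $h(c)$ at most once.
\item[(P2)] There is $\delta_0>0$ such that if $p\in h(L)$ is $\delta_0$-close to $h(c)$, then an arc of $W^s(p)$ of length at most $1$ joins $p$ to $h(c)$. Its length tends to $0$ with $\dist(p,h(c))$.
\item[(P3)] The length of an arc of $W^s$ is bounded in terms of its diameter.
\end{enumerate}
For (P3), note that a long arc of bounded diameter would cross some plane $h(U)$ twice.

Two distinct orbits $c,c'$ of one leaf \emph{merge} if $h(c)\cap h(c')\neq\emptyset$.

\begin{lemma}\label{l.fiber}
There is $D>0$ such that, for every stable leaf $L$ and $p\in h(L)$, the set $h^{-1}(p)\cap L$ is a point or an arc, of diameter at most $D$ in $L$. If two orbits merge, then so do any two orbits between them.
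\end{lemma}

\begin{proof}
The set is compact and meets each orbit at most once. By (c), the orbits that it meets form an interval. So it is a point or an arc, and the last assertion follows. This arc lies in a ball of uniform radius, which is covered by a bounded number of foliation boxes, and $L$ meets each box in at most one plaque.
\end{proof}

\begin{lemma}\label{l.ray}
If two orbits $c,c'$ of a stable leaf $L$ merge, then $h(c)\cap h(c')$ is a closed forward ray.
\end{lemma}

\begin{proof}
Let $p\in h(c)\cap h(c')$, and let $\gamma$ be a nontrivial arc of $W^s$ joining the two forward rays from $p$. We bound the length of $\gamma$ independently of all choices.

Let $A$ be the part of $h^{-1}(p)\cap L$ between $c$ and $c'$. In the plane $h(L)$, the arc $\gamma$ lies between $h(c)$ and $h(c')$, and on the forward side of $W^s(p)$. So each of its points has the form $h(\phi_t x)$ with $x\in A$ and $t>0$. By Lemma \ref{l.fiber} there is a uniform $T$ such that, for $t\ge T$, this point is $\delta_0$-close to both curves. If $\gamma$ contains such a point, its length is at most $2$ by (P1) and (P2). Otherwise $\gamma\subset h(\phi_{[0,T]}A)$, and (P3) bounds its length.

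The same bound applies to all backward iterates of $\gamma$, which is absurd. So there is no such $\gamma$, and by (P2) the two forward rays coincide. Since $c$ and $c'$ diverge in $L$ in the past, Lemma \ref{l.fiber} shows that $h(c)\ne h(c')$.
\end{proof}

The \emph{merging points} are the origins of these rays and of their unstable counterparts, and also their projections to $M$. Merging can be transported along $W^u$:

\begin{lemma}\label{l.slide}
There is $\delta_1>0$ with the following property. Let $c\neq c'$ be orbits of a stable leaf, and let $x\in c$ satisfy $h(x)\in h(c')$. If $c'$ and a stable leaf $L^*$ both pass within $\delta_1$ of $x$, then the orbits $U(c)\cap L^*$ and $U(c')\cap L^*$ merge.
\end{lemma}

\begin{proof}
The point $p=h(x)$ lies in $h(U(c))$ and in $h(U(c'))$. The images of the two new orbits pass near $p$, so $W^u(p)$ meets both, by (P2). They both lie in $h(L^*)$, which $W^u(p)$ meets only once.
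\end{proof}

\begin{proposition}\label{p.coherent}
If no two orbits merge, then $h$ is a homeomorphism and $f$ is dynamically coherent. If $f$ is chain transitive and dynamically coherent, then no two orbits merge.
\end{proposition}

\begin{proof}
Suppose that no orbits merge. Let $x,x'$ be nearby points with $h(x)=h(x')=p$, and let $c_0=L(x)\cap U(x')$. The leaf $W^u(p)$ meets $h(c_0)\subset h(L(x))$, and by (P1) it does so at $p$. Hence $c_0$ is the orbit of both $x$ and $x'$, and $x=x'$. So $h$ is locally injective, hence a covering of $M$, and it is homotopic to the identity. It is thus a homeomorphism, and it carries the weak foliations to the required invariant foliations.

Now let $f$ be chain transitive and coherent. Both properties pass to iterates and finite covers, so by Theorem \ref{t.FP} the planes $h(U)$ are the leaves of a foliation. If $c,c'\subset L$ merged, we would have $h(U(c))=h(U(c'))$. Near the merging point this plane meets $h(L)$ in a single arc, which would contain both $h(c)$ and $h(c')$. This contradicts the definition of the merging point. The unstable case is symmetric.
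\end{proof}

Merging depends only on the map $h$ of $\tM$. \emph{From now on we replace $M$ by the cover fixed in the Introduction, and $f$ and $\beta$ by iterates that lift to it and preserve the orientations of $M$ and of the weak foliations.}

\section{Growth of center leaves}\label{s.growth}

Let $\lambda_n$ be the least integer such that $\beta^n$ maps every orbit segment of length $1$ to one of length at most $\lambda_n$. Then $\lambda_{n+m}\le\lambda_n\lambda_m$. Put
$$\rho(\beta)=\lim_n\lambda_n^{1/n}=\inf_{n\geq1}\lambda_n^{1/n},\qquad \Lambda_n=\lambda_0+\dots+\lambda_{n-1}.$$
The property $\rho(\beta)=1$ is unchanged by iterates and finite covers. In this section we prove:

\begin{proposition}\label{p.subexp}
If $h$ is a homeomorphism, then $\rho(\beta)=1$.
\end{proposition}

For distinct orbits $c,c'$ of one leaf, let $q(c,c')$ be the point of $c$ whose distance to $c'$ along the horocycle is $1$.

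\begin{lemma}\label{l.pseudo}
There is an integer $K$ such that, for every lift $b$ of $\beta$ and every $n\geq0$, the points $b^nq(c,c')$ and $q(b^nc,b^nc')$ are at distance at most $K\Lambda_n$ along $b^nc$.
\end{lemma}

\begin{proof}
The space of pairs $(c,c')$ is compact modulo $G$, since a pair is determined by $q(c,c')$, a foliation and a side. This gives the case $n=1$. The error made at each step is stretched by at most $\lambda_j$ in the $j$ remaining steps.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.subexp}]
Choose $R_0$ so that, if $c,c'$ lie in one unstable leaf and $x\in c$ precedes $q(c,c')$ by at least $R_0$, then $h(x)$ is $\delta_0$-close to $h(c')$.

Let $[x,y]\subset c$ be a segment of length $R\ge R_0$, and choose $c'\subset U(c)$ with $q(c,c')=y$. An arc of $W^u$ joins $h(x)$ to $h(c')$. Since $h$ is injective, compactness bounds its length below by a positive constant that depends only on $R$. So there is $n(R)$ such that its image under $\hat b^n$ is longer than $1$ for all $n\ge n(R)$. By (P1) and (P2), the point $b^nx$ then cannot precede $q(b^nc,b^nc')$ by $R_0$ or more. By Lemma \ref{l.pseudo}, the segment $b^n[x,y]$ has length at most $R_0+K\Lambda_n$. Taking $R=\lambda_m+R_0$, we get for each $m$
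\begin{equation}\label{e.growth}
\lambda_{n+m}\le R_0+1+K\Lambda_n\quad\text{for all large }n.
\end{equation}

Suppose $\rho=\rho(\beta)>1$. The series $Z(r)=\sum\lambda_nr^n$ converges for $0<r<1/\rho$. Since $\lambda_n\ge\rho^n$, it tends to infinity as $r\uparrow1/\rho$. Multiplying \eqref{e.growth} by $r^n$ and summing gives
$$r^{-m}Z(r)\le \frac{Kr}{1-r}\,Z(r)+O(1)\qquad\text{as } r\uparrow 1/\rho .$$
Hence $\rho^m\le K/(\rho-1)$ for every $m$, which is impossible.
\end{proof}

\section{Wild self orbit equivalences}\label{s.wild}

The goal of this section is:

\begin{proposition}\label{p.wild}
If $\beta$ is wild, then $\rho(\beta)>1$.
\end{proposition}

We first recall the structure of the orbit space $\cO$ of the lifted flow. It is a plane with two transverse foliations by lines, on which $G$ and the lifts of $\beta$ act. We regard orbits as points of $\cO$, and call an orbit \emph{closed} if its stabilizer in $G$ is nontrivial. Two elements of $G$ are \emph{independent} if they have no common nontrivial power.

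A \emph{lozenge} is an open set $Q\subset\cO$ bounded by four half-leaves, its \emph{sides}, with a stable and an unstable side issuing from each of two \emph{corners}. Every leaf meeting $Q$ crosses the two sides of the other type, and a point lies in $Q$ if and only if both of its leaves meet $Q$.

The following facts are due to Barbot and Fenley \cite{Ba,Fe1,Fe2,BaF}; see also \cite{BM}. They use our orientability assumptions, and the fact that $\phi$ is not a suspension.
\begin{enumerate}
\item[(O1)] The stabilizer of a closed orbit is cyclic. A leaf contains at most one closed orbit, and a generator of its stabilizer acts as a translation on each half-leaf. A leaf that is not separated from some other leaf contains a closed orbit.
\item[(O2)] Let $t\in G\setminus\{1\}$ have a fixed point in $\cO$. Its fixed points, which are also those of its nontrivial powers, are the vertices of a locally finite tree $\cC(t)$ whose edges are the $t$-invariant lozenges. These lozenges are pairwise disjoint and meet no $t$-invariant leaf.
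\item[(O3)] A bi-infinite path in $\cC(t)$ is \emph{straight} if consecutive lozenges always share a stable side, or always share an unstable side. The leaves containing the shared sides are its \emph{separators}. In each direction they accumulate on an infinite family of non-separated leaves. The lozenges and shared sides fill an open set $S$, a \emph{scalloped region}, whose stabilizer is virtually $\Z^2$.
\item[(O4)] Every subgroup $A\cong\Z^2$ of $G$ contains some $t\neq1$ with a fixed point, and $A$ acts cocompactly on an axis $C(A,t)\subset\cC(t)$. At most two pairwise independent elements of $A$ have fixed points. There are two exactly when $C(A,t)$ is straight, and then the two axes fill the same scalloped region, one with stable and the other with unstable separators.
\item[(O5)] For each $t$-invariant lozenge $Q$ in $\cC(t)$ there is a \emph{Birkhoff strip} in $\tM$. It is invariant and cocompact under $t$, and is bounded by the two corners. Its interior is transverse to the flow and meets exactly the orbits of $Q$, once each.
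\end{enumerate}

\begin{lemma}\label{l.axis}
Let $b$ be a lift of an iterate of $\beta$ that commutes with $t$ and translates an axis $C\subset\cC(t)$.
\begin{enumerate}
\item Suppose $C$ is not straight. Then there are a vertex $a$ of $C$ and $\kappa>0$ such that the leaves $b^nL(a)$ are nested and, for each $p\in\tM$,
$$\dist(p,b^nL(a))\ge\kappa|n|-O(1).$$
Moreover, $b$ has no periodic point in $\cO$ and no periodic leaf.
\item Suppose $C$ is straight, with separators $\ell_i$, $i\in\Z$, and scalloped region $S$. Let $V_i$ be the region between $\ell_{-i}$ and $\ell_i$, and let $V=\bigcup V_i$. Then:
\begin{enumerate}
\item each leaf through a fixed point of $t$ lies in some $V_i$;
\item a leaf that meets $V$ and lies in no $V_i$ meets $V$ only inside $S$;
\item if $k\in G$ commutes with $b$ and $kS\neq S$, then $kV\cap V=\emptyset$.
\end{enumerate}
\end{enumerate}
\end{lemma}

\begin{proof}
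(1) At each vertex of $C$, the two adjacent lozenges lie in different quadrants. So one of the two leaves through the vertex separates them, and by (O2) it separates the two halves of $C$. Since $C$ is not straight, this happens for a stable leaf $L(a)$ and also for an unstable leaf. Hence, for some $j$, an unstable leaf separates $L(a)$ from $b^jL(a)$, and so no unstable leaf meets both. By the local product structure, the nested leaves $b^{nj}L(a)$ and $b^{(n+1)j}L(a)$ are a uniform distance apart in $\tM$. This gives the estimate. Every $b$-orbit in $\cO$ therefore has points on both sides of each $b^nL(a)$, which excludes periodic points and periodic leaves.

(2) A fixed point of $t$ is joined to $C$ by a finite path in $\cC(t)$. This path and the leaves through the point miss $\ell_i$ for large $|i|$, which proves (a).

A leaf as in (b) crosses two consecutive separators. It therefore enters a lozenge of $C$, and then crosses all the separators inside $S$. This proves (b).

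For (c), suppose $x\in V\cap kV$. For large $n$, the leaf $k\ell_0$ separates $b^{-n}x$ from $b^nx$. So it meets $V$, and hence lies in some $V_i$. The leaves $b^nk\ell_0$ then leave every $V_i$ as $n\to\pm\infty$, and each $V_i$ lies between two of them. By symmetry, the families $\{\ell_i\}$ and $\{k\ell_i\}$ are interlaced and $V=kV$. The same leaves therefore cross all members of either family. The traces of these leaves on $V$ fill $S$, so $kS=S$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.wild}]
We replace $\beta$ by an iterate when convenient.

\emph{Case (W1).} Let $\Sigma$ be the base of the piece and $z$ the class of the fiber. If $z$ had a fixed point in $\cO$, then $\pi_1(\Sigma)$ would act freely on $\cC(z)$, by (O1). The lifts of $\beta$ that normalize the group of the piece would preserve the minimal invariant subtree, whose quotient is a finite graph. Then $\beta$ would have finite order in $\operatorname{Out}(\pi_1(\Sigma))$, contrary to (W1). So $z$ has no fixed point.

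Let $g$ be a simple non-peripheral curve in the pseudo-Anosov subsurface. By (O4), some $g^iz^j$ with $i\ne0$ is represented by a closed orbit in $M$. The intersection number of $\beta_*^n(g)$ with $g$ grows exponentially. So the image of this orbit under $\beta^n$ has exponentially many essential crossings with the vertical torus over $g$. Its length grows exponentially, and $\rho>1$.

\emph{Case (W2).} Let $\Gamma$ be the group of the piece, and $b$ the lift that commutes with it. If $t\in\Gamma\setminus\{1\}$ has a fixed point, then $b$ acts on $\cC(t)$ without periodic vertices, so it translates an axis.

If the piece is all of $M$, this axis is not straight, since $G$ contains no $\Z^2$. By Lemma \ref{l.axis}(1), the $t$-invariant orbit $b^na$ is at distance at least $\kappa' n-O(1)$, with $\kappa'>0$, from the geodesic axis of $t$ in $\mathbb H^3$. So its projection to $M$ is exponentially long.

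Otherwise, choose a cusp subgroup $A\subset\Gamma$, an element $t\in A$ as in (O4), and $k\in\Gamma\setminus A$. The axis of $b$ is $C=C(A,t)$. Recall that $A$ is malnormal in $\Gamma$.

Suppose $C$ is straight. No nontrivial power of $k$ lies in $A$, so $kS\ne S$, and $V$ and $kV$ are disjoint $b$-invariant sets. The boundary leaf of $V$ that separates it from $kV$ is then $b$-invariant. By (O3) and (O1) it contains a closed orbit, which $b$ fixes. This contradicts (W2).

So $C$ is not straight. Take $a$ as in Lemma \ref{l.axis}(1). The connected $b$-invariant chain $kC$ has points on both sides of $L(a)$. None of its vertices lies on $L(a)$, because $t$ and $ktk^{-1}$ are independent. Hence $L(a)$ enters a lozenge of $kC$, and there is an orbit $c=U(a')\cap L(a)$ with $a'$ a vertex of $kC$. Put
$$x_n=q(b^nc,b^na'),\qquad y_n=q(b^nc,b^na).$$
By Lemma \ref{l.pseudo}, the segment $\sigma_n$ of $b^nc$ between these points has length $O(\Lambda_{n+1})$. It lies in $b^nL(a)$, so it avoids the ball of radius $\kappa n-O(1)$ about a base point $p$. Its endpoints stay at bounded distance from $kAk^{-1}p$ and from $Ap$, respectively.

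The group $G$ is hyperbolic relative to the groups of the components of the complement of the hyperbolic pieces \cite{Da,BW}. The subgroups $A$ and $kAk^{-1}$ lie in different peripheral subgroups, so $x_n$ and $y_n$ converge to different points of the Bowditch boundary. By Gerasimov's theorem \cite{Ge}, there is $\mu\in(0,1)$ with the following property: if lengths at distance $r$ from $p$ are rescaled by $\mu^r$, then the resulting completion maps continuously onto the Bowditch compactification. So the rescaled length of $\sigma_n$ is bounded away from zero, and its true length is at least a constant times $\mu^{-\kappa n}$. Hence $\rho>1$.
\end{proof}

\section{Dynamics of tame maps on half-leaves}\label{s.tame}

In this section $\beta$ is tame. Suppose first that $M$ is not hyperbolic. On the base of each Seifert piece, an iterate of $\beta$ acts as a product of Dehn twists about disjoint curves. Cut $M$ along the JSJ tori and the vertical tori over these curves. If this gives no tori, cut along one vertical torus over a non-separating curve. The family of tori is chosen in terms of the homotopy class of $\beta$ only.

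The group $G$ acts on the dual tree, with vertex groups $G_v$ and edge groups $G_e\cong\Z^2$. After passing to an iterate, the lifts of $\beta$ permute the edge groups, and for each vertex $v$ there is a lift $b_v$ of $\beta$ such that:
\begin{itemize}
\item if $v$ is hyperbolic, $b_v$ commutes with $G_v$ (by Mostow rigidity) and has a periodic point in $\cO$;
\item if $v$ is Seifert with fiber $z$, then $b_v$ normalizes $G_v$, commutes with $z$, and acts trivially on $G_v/\langle z\rangle$.
\end{itemize}

Let $\cQ$ be the family of all lozenges in the axes $C(G_e,t)$. By (O4) it is finite modulo $G$, and it is invariant under the lifts of $\beta$. From now on, a \emph{corner} is a corner of a member of $\cQ$.

If $M$ is hyperbolic, let $\cQ=\emptyset$, and let the corners be the lifts of one closed orbit. In this case a lift of an iterate of $\beta$ commutes with $G$ and fixes a point of $\cO$. It then preserves a dense set of leaves of each foliation, so it is the identity on $\cO$. Proposition \ref{p.structure} below is then trivial.

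A \emph{connection} is a non-closed orbit of the form $U(a')\cap L(a)$, where $a$ and $a'$ are corners. Let $\nu(c)$ be the number of lozenges of $\cQ$ that contain the orbit $c$. This number is invariant under the lifts of $\beta$. By a \emph{half-leaf} we now mean a component $H$ of $L(o)\setminus o$, with $o$ a corner, regarded as a line of orbits. Connections are dense in $H$. A lift of a positive iterate of $\beta$ is \emph{adapted} to $H$ if it fixes an orbit of $H$; it then fixes $o$ and preserves $H$ and its orientation.

\begin{proposition}\label{p.structure}
The number $\nu$ is finite on connections. Moreover:
\begin{enumerate}
\item if a connection $c$ lies in $Q\in\cQ$ and $a$ is a corner of $Q$, then $c^*=U(c)\cap L(a)$ is a connection and $\nu(c^*)<\nu(c)$;
\item every half-leaf has an adapted lift;
\item if $b$ is adapted to $H$ and $c\in H$ is a connection, then either $bc=c$, or $c$ lies in a lozenge $Q\in\cQ$ whose corners are fixed by $b$ and such that $b$ fixes no orbit of $Q\cap H$.
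\end{enumerate}
\end{proposition}

The proof needs three lemmas. Choose Birkhoff strips for the lozenges of $\cQ$, equivariantly; they form a locally finite family. The strips of an axis $C(G_e,t)$ form a plane $\Pi$, whose quotient by $G_e$ is homotopic in $M$ to the torus of $e$. Let $T_e\subset\tM$ be the corresponding lift of that torus. Then $\Pi$ is at bounded distance from $T_e$. A path whose endpoints are far from $T_e$ has the same intersection number modulo $2$ with $\Pi$ and with $T_e$.

\begin{lemma}\label{l.simple}
No corner lies in a lozenge of $\cQ$. Let $c=U(a')\cap L(a)$ be a connection. Then $\nu(c)<\infty$, and if $\nu(c)=0$, the stabilizers of $a$ and $a'$ fix a common vertex of the dual tree.
\end{lemma}

\begin{proof}
A corner $a$ is fixed by some $t\ne1$ in an edge group, so it stays at bounded distance from a lifted piece. Suppose $a$ lies in a lozenge of an axis $C(G_e,s)$. Then it crosses the corresponding plane $\Pi$ exactly once. No nontrivial power of $t$ can preserve $\Pi$, so both ends of $a$ go far from $T_e$. They do so on the same side, namely that of the lifted piece. This contradicts the parity of the intersection number.

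It follows that the only strips meeting a thin neighborhood of $a$ are those bounded by $a$. They meet $L(a)\cup U(a)$ only in $a$. So $c$ meets no strip near its two ends, and $\nu(c)<\infty$.

Suppose $\nu(c)=0$, and let $x\in c$. For $t$ in the stabilizer of $a$, join $x$ to $tx$ as follows: flow forward to the thin neighborhood of $a$, move inside the half-leaf, and flow backward along $tc$. This path meets no strip. The same works for $a'$. So for every $g$ in the group generated by the two stabilizers, $x$ and $gx$ are joined by a path that misses all the planes $\Pi$. Thus $T_e$ can separate $x$ from $gx$ only if it passes within a fixed distance of one of them, and this happens for a bounded number of edges $e$. The group has a bounded orbit in the tree, so it fixes a vertex.
\end{proof}

For $Q,Q'\in\cQ$, write $Q\prec Q'$ if both unstable sides of $Q$ meet $Q'$ and both stable sides of $Q'$ meet $Q$. In that case every unstable leaf meeting $\overline Q$ meets $Q'$, and every stable leaf meeting $\overline{Q'}$ meets $Q$.

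\begin{lemma}\label{l.cross}
If an unstable side of $Q$ meets $Q'$, or a stable side of $Q'$ meets $Q$, then $Q\prec Q'$. Any two distinct intersecting lozenges of $\cQ$ are comparable.
\end{lemma}

\begin{proof}
Suppose the unstable side of $Q$ at the corner $a$ meets $Q'$. The set $U(a)\cap\overline{Q'}$ is a segment, and it does not contain $a$, by Lemma \ref{l.simple} and (O1). So the side contains this segment, and crosses both stable sides of $Q'$. These therefore meet $Q$. By the symmetric argument they cross both unstable sides of $Q$, which therefore meet $Q'$. The second case is the same. Finally, two intersecting lozenges coincide if neither meets a side of the other.
\end{proof}

The next lemma is where tameness enters.

\begin{lemma}\label{l.base}
A connection $c=U(a')\cap L(a)$ with $\nu(c)=0$ is fixed by a lift of a positive iterate of $\beta$.
\end{lemma}

\begin{proof}
Suppose first that $c$ lies in the scalloped region of a straight axis $C(G_e,s)$. Since $\nu(c)=0$, it lies on a separator of each of the two axes that fill this region. There are finitely many such orbits modulo $G$, and the lifts of $\beta$ permute them, so we are done. We assume from now on that $c$ lies in no such region.

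Choose nontrivial elements $t,t'$ of edge groups that fix $a$ and $a'$, respectively. They are independent, since $c$ is not closed. By Lemma \ref{l.simple} they fix a common vertex $v$. Hence $t\in G_e$ and $t'\in G_{e'}$ for some edges $e,e'$ at $v$. Put $b=b_v$, $C=C(G_e,t)$ and $C'=C(G_{e'},t')$.

\emph{Step 1: $b$ commutes with $t$ and $t'$, and preserves $C$ and $C'$.} This is clear if $v$ is hyperbolic. If $v$ is Seifert, then $btb^{-1}=tz^j$, with $j=0$ when $t\in\langle z\rangle$. If $j\ne0$, the elements $b^ntb^{-n}=tz^{nj}$ are pairwise independent and have fixed points, contrary to (O4). So $b$ commutes with $t$. It normalizes $G_e$, so it preserves $C$. The same holds for $t'$.

\emph{Step 2: we may assume that $b$ fixes $a$ or $a'$.} Suppose some $g\in G_e\cap G_{e'}$ is independent of $t$. Then $g$ translates $C$, so some $b^ig^j$ with $i>0$ fixes every vertex of $C$. Since $\cC(t)$ is locally finite, a power of this lift fixes $a$. It has the properties in Step 1, and we use it in place of $b$. This argument, or its counterpart for $t'$, applies with $g=z$ if $v$ is Seifert, and with $g=t'$ if $e=e'$.

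It remains to treat the case where $v$ is hyperbolic and $e\neq e'$, so that $G_e\cap G_{e'}=\{1\}$. Suppose $a$ is not $b$-periodic. Then $b$ translates $C$. Since $b$ has a periodic point, Lemma \ref{l.axis}(1) shows that $C$ is straight. Let $S$ and $V$ be as in Lemma \ref{l.axis}(2). No nontrivial power of $t'$ lies in $G_e$, so $t'S\ne S$, and thus $t'V\cap V=\emptyset$. The $t'$-invariant leaf $U(a')$ is therefore not contained in $V$. But it meets $V$ at $c\in L(a)$. Hence $c\in S$, which was excluded. So a power of $b$ fixes $a$.

\emph{Step 3.} By symmetry, say $ba=a$. If $a'$ is $b$-periodic, then so is $c$, and we are done. Otherwise $b$ translates $C'$. Since $b$ preserves the leaf $L(a)$, the axis $C'$ is straight. Apply Lemma \ref{l.axis}(2) to $C'$. We have $c\in U(a')\subset V$, and $L(a)$ contains all the points $b^nc$, so $L(a)$ lies in no $V_i$. Hence $c$ lies in the scalloped region of $C'$, which was excluded.
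\end{proof}

\begin{proof}[Proof of Proposition \ref{p.structure}]
Finiteness is part of Lemma \ref{l.simple}.

(1) The orbit $c^*$ lies on a stable side of $Q$. If $c^*\in Q'\in\cQ$, then $Q'\prec Q$ by Lemma \ref{l.cross}. So both leaves of $c$ meet $Q'$, and $c\in Q'$. Since $Q$ contains $c$ but not $c^*$, we get $\nu(c^*)<\nu(c)$.

(2) Let $c\in H$ be a connection. If $\nu(c)>0$, let $Q$ be the largest lozenge containing $c$, for the order $\prec$. The endpoints of the interval $Q\cap H$ are connections in $H$. A lozenge $Q'\in\cQ$ containing one of them would satisfy $Q\prec Q'$ and would contain $c$. So $\nu=0$ at both endpoints. In either case $H$ contains a connection with $\nu=0$, and Lemma \ref{l.base} gives an adapted lift.

(3) We use induction on $\nu(c)$, for all pairs $(H,b)$ at once.

Let $\nu(c)=0$. By Lemma \ref{l.base}, some lift fixes $c$, and hence fixes $o$. After taking a power, it has the form $t^jb^i$, where $i>0$ and $t$ generates the stabilizer of $o$. Now $t$ translates $H$ and commutes with $b$, and $b$ has fixed points in $H$. So $t^jb^i$ has a fixed point in $H$ only if $j=0$. Thus $b^ic=c$, and then $bc=c$.

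Let $\nu(c)>0$, and take $Q$ as in (2). By the previous case, $b$ fixes the endpoints of $Q\cap H$, and so it fixes the corners of $Q$. If $b$ fixes no orbit of $Q\cap H$, we are done. Otherwise $b$ fixes an unstable leaf that crosses $Q$, so it is adapted to a stable side $H^*$ of $Q$. By (1), the induction hypothesis applies to $c^*=U(c)\cap H^*$. If $bc^*=c^*$, then $bc=c$. If not, $c^*$ lies in a lozenge $Q'$ whose corners are fixed by $b$ and which meets no $b$-invariant unstable leaf. By the proof of (1), $Q'$ contains $c$.
\end{proof}

\section{Proof of Theorem \ref{t.main}}\label{s.proof}

Let $\beta$ be tame. There are finitely many half-leaves modulo $G$, and powers of adapted lifts are adapted. So there is an iterate $\beta^N$ which has an adapted lift $b_H$ for every half-leaf $H$. By symmetry, we may require the same for the unstable half-leaves at the corners. Consider the condition
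\begin{itemize}
\item[$(*)$] for each stable or unstable half-leaf $H$ at a corner $o$, no two orbits of $H\cup\{o\}$ that are fixed by $b_H$ merge.
\end{itemize}
If $(*)$ fails, the merging point of the two orbits is fixed by $\hat b_H$. It projects to a fixed point of $f^N$.

\begin{proposition}\label{p.star}
If $(*)$ holds, then no two orbits merge.
\end{proposition}

Assume $(*)$, fix a stable half-leaf $H$ at a corner $o$, and write $b=b_H$. The set of orbits of $H$ fixed by $b$ is closed and is invariant under the stabilizer of $o$. So it accumulates at both ends of $H$. We call its complementary intervals \emph{gaps}.

\begin{lemma}\label{l.drift}
The lift $b$ moves every point of the orbit $o$ forward. If $c=\lim_{n\to\infty}b^{-n}c'$ for an orbit $c'$ in a gap, then $b$ has no fixed point on $c$.
\end{lemma}

\begin{proof}
Let $c$ be either $o$ or a limit as in the statement. In both cases there are orbits $c''\in H$, arbitrarily close to $c$, such that $b^nc''$ converges to a fixed orbit $c_+\neq c$. Suppose $\hat b$ fixes a point $p\in h(c)$. By (P2), we can choose $c''$ so that $W^s(p)$ meets $h(c'')$ at a point $y$. Since $\hat b^ny\to p$, we get $p\in h(c_+)$. This contradicts $(*)$.

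It remains to exclude that $b$ moves the points of $o$ backward. Take a fixed orbit $c''\in H$ close to $o$, and an arc of $W^s$ from $h(o)$ to $h(c'')$. It is nontrivial by $(*)$. Its backward iterates become arbitrarily long and join the same two curves. But their endpoints on $h(o)$ would move forward without bound, and there the two curves are $\delta_0$-close. This contradicts (P1) and (P2).
\end{proof}

\begin{lemma}\label{l.push}
Suppose $c_1,c_2\in H$ merge. Then $b^{-n}c_1$ and $b^{-n}c_2$ converge to the same orbit $c_\infty\in H$. Moreover, for every point $w\in c_\infty$ there are arbitrarily large $n$ and points $w_n\in b^{-n}c_1$, with $w_n\to w$ and $h(w_n)\in h(b^{-n}c_2)$.
\end{lemma}

\begin{proof}
Each sequence $b^{-n}c_i$ is monotone, and converges to a fixed orbit $c_i^\infty\in H$. Let $u$ be a function on $L(o)$ which is constant on stable horocycles and satisfies $u(\phi_sy)=u(y)+s$. Take $x\in c_1$ with $h(x)\in h(c_2)$, and put $x_n=b^{-n}x$. Then $h(x_n)\in h(b^{-n}c_2)$.

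By Lemma \ref{l.drift} and compactness, $b$ increases $u$ by a definite amount on $o$. The orbits $b^{-n}c_1$ stay in a compact interval, so they are uniformly forward asymptotic to $o$. By uniform continuity there is $u_0$ such that $u(by)>u(y)$ for all points $y$ of these orbits with $u(y)\ge u_0$. Hence $u(x_{n+1})\le\max\{u_0,u(x_n)\}$, and $u(x_n)$ is bounded above by some $u_1$.

By Lemma \ref{l.ray}, the point of $b^{-n}c_1$ at height $u_1$ is mapped by $h$ into $h(b^{-n}c_2)$. Passing to the limit, $h(c_1^\infty)$ meets $h(c_2^\infty)$. By $(*)$, the two limits are one orbit $c_\infty$.

At least one $c_i$ differs from $c_\infty$, and so lies in a gap. By Lemma \ref{l.drift}, $b$ has no fixed point on $c_\infty$. Then $u(x_n)$ is not bounded below, since otherwise the limit points of $x_n$ would form a nonempty compact $b$-invariant subset of the line $c_\infty$. So $u(x_n)<u(w)$ for infinitely many $n$. For these $n$, let $w_n$ be the point of $b^{-n}c_1$ at height $u(w)$, and apply Lemma \ref{l.ray}.
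\end{proof}

\begin{proof}[Proof of Proposition \ref{p.star}]
By symmetry it is enough to consider stable leaves. Suppose two orbits of a stable leaf merge. They are forward asymptotic, their images share a forward ray, and the stable leaves of corners are dense. So Lemma \ref{l.slide} gives two merging orbits in the stable leaf of a corner. By Lemma \ref{l.fiber} and the density of connections, some connection $c_1$ merges with another orbit $c_2$ of its half-leaf $H$. Choose such a pair with $\nu(c_1)$ minimal. Let $b=b_H$, and let $c_\infty$ be given by Lemma \ref{l.push}.

By Proposition \ref{p.structure}(3) there are two possibilities:
\begin{enumerate}
\item[(i)] $c_\infty=c_1$ is fixed by $b$;
\item[(ii)] all the orbits $b^{-n}c_1$ lie in a lozenge $Q\in\cQ$, and $c_\infty$ is an endpoint of $Q\cap H$.
\end{enumerate}
In both cases $c_\infty\subset U(a)$ for a corner $a$, which in case (ii) is a corner of $Q$. Choose $w\in c_\infty$ so far in the past that it is within $\delta_1/2$ of $a$. By Lemmas \ref{l.push} and \ref{l.slide}, for some large $n$ the orbits
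$$c_i^*=U(b^{-n}c_i)\cap L(a),\qquad i=1,2,$$
merge.

In case (i), $c_1^*=a$. Let $H^*$ be the half-leaf at $a$ that contains $c_2^*$. There is an orbit fixed by $b_{H^*}$ between $a$ and $c_2^*$. By Lemma \ref{l.fiber} it merges with $a$, contrary to $(*)$.

In case (ii), $c_1^*$ is a connection and $\nu(c_1^*)<\nu(c_1)$, by Proposition \ref{p.structure}(1). By Lemma \ref{l.fiber} it merges with nearby orbits of its half-leaf. This contradicts minimality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.main}]
Suppose $f$ is coherent. By Proposition \ref{p.coherent}, no orbits merge and $h$ is a homeomorphism. In particular (2) holds. Proposition \ref{p.subexp} gives $\rho(\beta)=1$, and Proposition \ref{p.wild} then gives (1).

Conversely, suppose $\beta$ is tame and no fixed point of $f^N$ is a merging point. Here $N$ includes the iterates taken earlier, and depends only on $\phi$ and $\beta$. Then $(*)$ holds. By Propositions \ref{p.star} and \ref{p.coherent}, $f$ is coherent.
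\end{proof}

\section{Proof of Theorems \ref{t.growth} and \ref{t.real}}

We use the following description of the maps $f_T=\phi_T\circ\psi\circ\phi_T$.

\begin{theorem}[\cite{BGHP}; \cite{BFP}, Theorem A and its proof; \cite{BoM}, Appendix B]\label{t.examples}
For large $T$, the map $f_T$ is partially hyperbolic and has a model $(\phi,\beta_T,h_T)$. As $T\to\infty$, its three bundles converge uniformly to those of $\phi$, and $h_T$ converges uniformly to the identity.

If $M$ and the weak foliations are oriented and a self orbit equivalence $\beta$ preserves these orientations, then $\psi$ can be chosen so that, for large $T$, $\beta_T(x)=\phi_{\tau_T(x)}(\beta(x))$ with $\tau_T$ continuous.
\end{theorem}

We need to know that an orbit fixed by an adapted lift is never far from another one.

\begin{lemma}\label{l.neighbor}
There are $0<\delta<\Delta$, depending only on $\phi$ and $\cQ$, with the following property. Let $b$ be adapted to a half-leaf $H$, and let $x$ be a point of an orbit $c\in H$ fixed by $b$. Then an orbit fixed by $b$ crosses the stable or the unstable horocycle of $x$ at a distance from $x$ between $\delta$ and $\Delta$.
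\end{lemma}

\begin{proof}
Follow the stable horocycle from $x$, away from the corner of $H$. We are done if a fixed orbit crosses it at a distance between $1$ and $2$. Otherwise that segment lies in a gap. By Proposition \ref{p.structure}(3) and the density of connections, this gap is $Q\cap H$ for some $Q\in\cQ$ whose corners are fixed by $b$. Let $y$ be the point where the horocycle enters $Q$, possibly $y=x$. It lies on a fixed orbit $c_1\subset U(a)$, where $a$ is a corner of $Q$. The stable horocycle of $y$ stays in $Q$ for a length at least $1$.

On the unstable side of $Q$ at $a$, the length of the stable horocycle across $Q$ is a continuous function. It is invariant under a generator $t$ of the stabilizer of $a$, and it decays exponentially along the flow. Modulo $t$, the points of this side at horocyclic distance $1$ from $a$ form a compact set. Hence $y$ is at bounded distance from $a$ along its unstable horocycle.

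The orbits $t^jc_1$ are fixed by $b$. They cross this unstable horocycle at distances from $a$ which are unbounded and have bounded consecutive ratios. So one of them, $c_2$, crosses it at a distance from $y$ between $1$ and some $\Delta_1$. Since $\cQ$ is finite modulo $G$, the constant $\Delta_1$ is uniform.

Choose $\delta<1/2$ small in terms of $\Delta_1$. If the horocyclic distance from $x$ to $y$ is at least $\delta$, the orbit $c_1$ is the one we want. If not, the fixed orbit $U(c)\cap L(c_2)$ crosses the unstable horocycle of $x$ at a distance between $1/2$ and $2\Delta_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.real}]
All the maps $\beta_T$ are homotopic to $\psi$. So the same family $\cQ$, and the same constants $\delta$ and $\Delta$, serve for every tame $\beta_T$. Passing to iterates and covers does not affect the convergence in Theorem \ref{t.examples}.

Suppose $(*)$ fails for a tame $\beta_T$ with $T$ large, say in a stable half-leaf $H$. Then $\hat b_H$ fixes a point $p=h_T(x)$, where $x$ lies on a fixed orbit of $H$. Let $c''$ be the fixed orbit given by Lemma \ref{l.neighbor}, and say that it crosses the stable horocycle of $x$; the other case is the same. By Theorem \ref{t.examples}, the leaf $W^s(p)$ follows this horocycle closely for length $\Delta+1$, and $h_T(c'')$ is close to $c''$. The constants in (P2) are uniform for large $T$. So $W^s(p)$ meets $h_T(c'')$ at a point other than $p$. By (P1) this point is unique, so it is fixed by $\hat b_H$. But a leaf of $W^s$ cannot contain two fixed points.

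Thus $(*)$ holds. By Propositions \ref{p.star} and \ref{p.coherent}, $h_T$ is a homeomorphism and $f_T$ is coherent. The last assertion follows from the second part of Theorem \ref{t.examples}, since tameness depends only on the action of the lifts on $G$ and on $\cO$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.growth}]
If $\beta$ is wild, then $\rho(\beta)>1$ by Proposition \ref{p.wild}. Let $\beta$ be tame. In our cover, the previous proof gives a model $(\phi,\beta_T,h_T)$ in which $h_T$ is a homeomorphism and $\beta_T$ differs from $\beta$ by a bounded displacement along the orbits. By Proposition \ref{p.subexp}, $\rho(\beta_T)=1$. Summing the displacements as in Lemma \ref{l.pseudo}, we get
$$\lambda_n(\beta)\le\lambda_n(\beta_T)+O(\Lambda_n(\beta_T)).$$
Hence $\rho(\beta)=1$.
\end{proof}

\end{document}
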